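\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{prop}[Th]{Proposition}
\newtheorem{cor}[Th]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Dominos and weakly coupled Ising layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ising model on $\Z^3$, or on a slab with at least two layers, with coupling $1$ inside the layers and a small coupling $R$ between them. We show that the critical temperature exceeds Onsager's by an amount of exact order $R^{4/7}$, as predicted by Abe and Suzuki. At Onsager's temperature the spontaneous magnetization has exact order $R^{1/14}$.

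The proof uses the correspondence between dominos and the critical Ising model that underlies Russkikh's hedgehog domains. It turns two coupled critical layers into a monomer-dimer model. An inequality for matchings then provides a finite-size criterion for long-range order that survives a change of temperature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
An Ising configuration on a graph assigns a spin $\pm1$ to each vertex. We work on $\Z^2\times I$, where $I=\Z$ or $I=\{1,\dots,k\}$ with $k\ge2$. The sets $\Z^2\times\{i\}$ are called \emph{layers}, and the edges between layers are called \emph{rungs}. A configuration has weight
\[
\exp\Big(\beta\sum_{xy\text{ in a layer}}\sigma_x\sigma_y+\beta R\sum_{xy\text{ a rung}}\sigma_x\sigma_y\Big).
\]
Let $\langle\cdot\rangle^+$ be the infinite-volume plus state, and let $\beta_c(I,R)$ be the infimum of those $\beta$ for which $\langle\sigma_x\rangle^+>0$. For $R=0$ the layers are independent and the critical point is $\beta_0=\frac12\log(1+\sqrt2)$.

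The behaviour for small $R$ is the basic example of a dimensional crossover. Abe~\cite{Abe} and Suzuki~\cite{Suz} predicted from scaling that the critical point moves by $R^{1/\gamma}$, where $\gamma=7/4$ is the planar susceptibility exponent. Liu and Stanley~\cite{LS} supported this by rigorous relations for the first derivatives of the susceptibility at $R=0$. Two layers were studied by series expansions~\cite{OE} and by field theory~\cite{LLM}. The same question is asked for percolation, see~\cite{GSS}.

The bound $\beta_0-\beta_c\le CR^{4/7}$ follows from classical mean-field inequalities. In the other direction, the method of~\cite{BGK} shows that the shift is positive, but it does not see the exponent. To our knowledge the following has remained open, even for two layers.

\medskip
\noindent{\bf Open problem (\cite{Abe,Suz}).} {\it Show that $\beta_0-\beta_c(I,R)$ is of order $R^{4/7}$ as $R\to0$.}
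\medskip

One has to produce order on the high-temperature side of $\beta_0$. The rungs are not a small perturbation beyond the length $R^{-4/7}$, and the graph is not planar, so that duality and the exact solution do not apply to it. We solve the problem and also determine the size of the order parameter.

\begin{Th}\label{main}
There are $c,C,R_0>0$, independent of $I$, such that for $0<R\le R_0$
\[
cR^{4/7}\le\beta_0-\beta_c(I,R)\le CR^{4/7}.
\]
Moreover, if $\beta_0-cR^{4/7}\le\beta\le\beta_0$, then $cR^{1/14}\le\langle\sigma_x\rangle^+\le CR^{1/14}$ at every vertex $x$.
\end{Th}

The lower bounds come from the case of two layers, where we also control the correlations.

\begin{Th}\label{two}
Let $I=\{1,2\}$, and let $R,\beta$ be as in the second part of Theorem~\ref{main}. If $x$ and $y$ lie on a coordinate line of one layer and $|x-y|\ge CR^{-4/7}$, then
\[
0\le\langle\sigma_x\sigma_y\rangle^+-\langle\sigma_x\rangle^+\langle\sigma_y\rangle^+\le CR^{1/7}\exp(-cR^{4/7}|x-y|).
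\]
\end{Th}

\begin{cor}\label{nnn}
The bounds of Theorem~\ref{main} also hold for the Ising model on $\Z^2$ with coupling $1$ between diagonal neighbours and coupling $R$ between nearest neighbours.
\end{cor}

We do not prove that $R^{-4/7}(\beta_0-\beta_c)$ converges, and we make no claim about the exponents at $\beta_c(I,R)$ itself.

Our starting point is the idea of Russkikh~\cite{Rus}. She divides the vertices of the square grid into three classes, so that the unit squares of a domino tiling become the corners of a critical Ising model. On hedgehog domains the coupling function then solves the boundary value problem of the Ising fermion, and Ising methods apply to dominos. The exact identities behind this correspondence are due to Dub\'edat~\cite{Dub}, who also related monomers to order and disorder variables; see also~\cite{BT}. Hedgehog domains were placed in that framework in~\cite{DLQ}.

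We use the same three classes on a torus, and pass information in the opposite direction. One layer sits on the first class and the other layer on the second. The rungs become monomers with nonnegative weights. (Heilmann and Lieb~\cite{HL} represented a magnetic field by monomers in a related way.) A change of boundary conditions makes the graph non-bipartite, and its bipartite double cover is the torus of twice the length. An inequality of Alon and Friedland~\cite{AF}, see also~\cite{Csi}, now compares the two tori. It says that if a domain wall is costly, then a single eigenvalue dominates the transfer matrix. This step is the main new point of the paper.

Three further steps complete the proof. First, crossing estimates show that a domain wall is costly at $\beta_0$ on a torus of size $KR^{-4/7}$, with $K$ large. Related gluing arguments appear in~\cite{CJN,DGT}. Second, the dominance of one eigenvalue is stable when $\beta$ moves by a small multiple of $R^{4/7}$. Third, it passes to larger tori by a doubling argument, which we take from the proof of the Haldane gap in~\cite{OAI}; see also~\cite{Gro}.

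\medskip
\noindent{\bf Organization of the paper.} Section~\ref{not} fixes the notation. The monomer-dimer representation is the subject of Section~\ref{dim}. In Section~\ref{lock} we estimate the cost of a domain wall at $\beta_0$, and in Section~\ref{temp} we change the temperature. Section~\ref{end} contains the doubling argument and the proofs of the results stated above.

\section{Notation}\label{not}
Constants $c,C$ are positive and may change from line to line. Distances are measured in the supremum norm, and $B(p,r)$ is the box of radius $r$ around $p$. We omit integer parts in the sizes of boxes. The inequalities of Griffiths, FKG and GHS are used without further reference.

Let $\alpha=(\alpha_1,\alpha_2)\in\{\pm\}^2$. A configuration of type $\alpha$ on the $m\times n$ torus is a map $\sigma\colon\Z^2\to\{\pm1\}$ with $\sigma_{v+(m,0)}=\alpha_1\sigma_v$ and $\sigma_{v+(0,n)}=\alpha_2\sigma_v$. For $0\le t<1$ put
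\[
Z^\alpha_{m,n}(\beta,t)=\sum_{\sigma,\tau\text{ of type }\alpha}\exp\Big(\beta\sum_{vv'}(\sigma_v\sigma_{v'}+\tau_v\tau_{v'})\Big)\prod_v(1+t\sigma_v\tau_v),
\]
where $vv'$ and $v$ run over the edges and vertices of the torus. For $t=\tanh(\beta R)$ this is proportional to the partition function of two layers. We treat $\beta$ and $t$ as independent parameters until Section~\ref{end}.

Let $Y^\alpha[S]$ be the partition function of one layer with $\sigma_S=\prod_{v\in S}\sigma_v$ inserted, for $S$ in a fixed fundamental domain. Then
\begin{equation}\label{exp}
Z^\alpha_{m,n}=\sum_St^{|S|}\,Y^\alpha[S]^2,\qquad |Y^\alpha[S]|\le Y^{++}[S],
\end{equation}
where the inequality follows from the high-temperature expansion. In particular $Z^\alpha\le Z^{++}$. The main objects of the paper are
\[
\ZZ_{m,n}=\frac12\sum_\alpha Z^\alpha_{m,n}\qquad\text{and}\qquad\Theta(m,n)=\log\frac{\ZZ_{m,n}^2}{\ZZ_{2m,n}}.
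\]
Note that $\ZZ_{m,n}=\ZZ_{n,m}$.

Let $V^\pm$ be the symmetric, positive definite transfer matrix of one layer on a column of height $n$, with $\alpha_2=\pm$. Let $G$ be the diagonal matrix $\prod_v(1+t\sigma_v\tau_v)$ of one column, and put
\[
\T^\pm=G^{1/2}(V^\pm\otimes V^\pm)G^{1/2}.
\]
These matrices commute with the flip $F$ of all spins in both layers. We have $Z^{+\pm}=\tr(\T^\pm)^m$ and $Z^{-\pm}=\tr F(\T^\pm)^m$. Therefore
\begin{equation}\label{trace}
\ZZ_{m,n}=\tr\T^m,\qquad\text{where }\T=\T^+|_{F=1}\oplus\T^-|_{F=1}.
\end{equation}

We need three facts about the Ising model on $\Z^2$. Let $\chi(\beta)$ be its susceptibility and $M(\beta,h)$ its magnetization in the field $h$.
\begin{enumerate}
\item[(I1)] At $\beta_0$ one has $\langle\sigma_0\rangle^+_{B(0,r)}\le Cr^{-1/8}$, see~\cite{DHN}.
\item[(I2)] For $\beta_0/2\le\beta\le\beta_0$ one has $\chi(\beta)\le C(\beta_0-\beta)^{-7/4}$, and $\langle\sigma_0\sigma_x\rangle\ge c|x|^{-1/4}$ whenever $x\ne0$ and $|x|(\beta_0-\beta)\le1$, see~\cite{WMTB,DM}.
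\item[(I3)] $M(\beta_0,h)\le Ch^{1/15}$ for $h>0$, see~\cite{CGN}.
\end{enumerate}

\section{Two critical layers as a monomer-dimer model}\label{dim}
In this section we write $\ZZ_{m,n}$ at $\beta=\beta_0$ as a sum over matchings, and derive two inequalities from this.

\subsection{The graph}
Consider the square grid on the $2m\times2n$ torus. As in~\cite{Rus}, divide its vertices into the classes $\V_\circ$ (both coordinates even), $\V_\bullet$ (both odd) and $\V_\diamond$ (the rest). Each unit square $x$ has one vertex $v(x)\in\V_\circ$, one vertex $f(x)\in\V_\bullet$, and two opposite vertices in $\V_\diamond$. Place $\sigma$ on $\V_\circ$, and place $\tau$ on $\V_\bullet$ by a shift through $(1,1)$. The rungs then correspond to the squares whose lower left vertex is in $\V_\circ$. Put $t_x=t$ for these squares and $t_x=0$ for all others.

We define a graph $H$ with weights on edges and vertices.
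\begin{enumerate}
\item[$\rhd$] For $d\in\V_\diamond$ take a $4$-cycle with vertices $(d,x)$, where $x$ runs over the four squares at $d$. Its edges have weight $2^{-1/2}$.
\item[$\rhd$] For a square $x$ with vertices $d,d'\in\V_\diamond$ add a \emph{link}, the path $(d,x),\,x,\,(d',x)$ through a new vertex $x$. Its two edges have weight $w_x=\sqrt{1-t_x^2}$. Its middle vertex has weight $t_x$, and its ends have weight $t_x/(1+w_x)$.
\end{enumerate}
A \emph{twisted link} is a single edge from $(d,x)$ to $(d',x)$ of weight $1-t_x^2$, with both ends of weight $t_x$. Let $H'$ be obtained from $H$ by twisting the links of one column of squares.

The weight of a matching is the product of the weights of its edges and of its uncovered vertices. Denote the sum over all matchings by $Z(\cdot)$. For $t=0$ the matchings of $H$ with nonzero weight are the domino tilings of the torus: each domino is an edge in the cycle of the unique vertex of $\V_\diamond$ on its middle segment.

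The next identity is a form of the duality in~\cite{Dub}. We give a direct proof.

\begin{prop}\label{ident}
At $\beta=\beta_0$ one has $Z(H)=4^{-mn}\ZZ_{m,n}$ and $Z(H')=4^{-mn}\cdot\frac12\sum_\alpha\alpha_2Z^\alpha_{m,n}$.
\end{prop}

\begin{proof}
For a matching, give $(d,x)$ the label $1$ if it is covered by an edge of its $4$-cycle, and the label $0$ otherwise. Fix the labels $a,a'$ of the ends of a link, and sum over the matchings of the link. An ordinary link gives $t_x$ if $a=a'$ and $1$ if $a\ne a'$. This equals
\[
\frac12\sum_{s_x=\pm1}s_x(1+t_xs_x)\,s_x^{a+a'}.
\]
A twisted link gives $1$ if $a=a'$ and $t_x$ otherwise, which is the same expression with one more factor $s_x$.

Now fix all $s_x$ and sum over the matchings of each $4$-cycle. If $s_1,\dots,s_4$ are the signs around $d$ in cyclic order, the result is
\[
\rho_d=1+2^{-1/2}(s_1+s_3)(s_2+s_4)+s_1s_2s_3s_4.
\]
It vanishes unless $s_1s_2s_3s_4=1$. If this condition holds at every $d$, then $s_x=\sigma_{v(x)}\tau_{f(x)}$ for two configurations $\sigma,\tau$ of a common type $\alpha$, and the pair is unique up to a global sign.

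The vertex $d$ is the midpoint of one edge of each layer. Let $e$ and $e'$ be the products of the spins across these two edges. Since $e^{\pm2\beta_0}=\sqrt2\pm1$,
\[
\rho_d=2+\sqrt2\,(e+e')=\pm2\exp(\beta_0(e+e')),
\]
and the sign is negative exactly when $e=e'=-1$. Such vertices $d$ are the crossings of the domain walls of $\sigma$ with those of $\tau$. The two systems of walls have the same homology class modulo $2$, so they cross an even number of times. Also $\prod_xs_x=1$, because the squares can be partitioned into quadruples around vertices of $\V_\diamond$. Thus all signs cancel.

There are $4mn$ links and $2mn$ cycles, which gives the first formula. For the second, the product of $s_x$ along a column telescopes to $\alpha_2$.
\end{proof}

\subsection{The double cover}
\begin{prop}\label{cover}
At $\beta=\beta_0$ one has $\ZZ_{2m,n}\ge\big(\frac12\sum_\alpha\alpha_2Z^\alpha_{m,n}\big)^2$.
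\end{prop}

\begin{proof}
Let $\widetilde H$ be the bipartite double cover of $H'$. We first recall the argument of~\cite{AF} for the inequality $Z(H')^2\le Z(\widetilde H)$. A matching of $\widetilde H$ is a set of oriented edges of $H'$ with all in-degrees and out-degrees at most one. Both such a set and a pair of matchings of $H'$ project to a disjoint union of doubled edges, paths and cycles, and in both cases the weight depends only on this union, in the same way. A path or an even cycle has two orientations and two decompositions into matchings. An odd cycle has two orientations and no decomposition. All weights are nonnegative, so the inequality follows.

Give $(d,x)$ the chessboard colour of $x$, and give the middle vertex $x$ the opposite colour. The only edges of $H'$ with ends of equal colour are the twisted links. Each of them joins a cycle on the left of the chosen column to a cycle on its right. Hence $\widetilde H$ is the graph of the $2m\times n$ Ising torus with two twisted columns. In the proof of Proposition~\ref{ident} these columns contribute the factor $\alpha_2^2=1$. So $Z(\widetilde H)=4^{-2mn}\ZZ_{2m,n}$, and the claim follows.
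\end{proof}

\subsection{A bound by pairings}
Let $\langle\cdot\rangle_\beta$ denote the expectation for one layer of type $++$.

\begin{lemma}\label{pair}
Let $\beta\le\beta_0$, $\ell/2\le m\le2\ell$, $n=2\ell$ and $t\ell^{7/4}\le2K$. Let $A_1,A_2$ be disjoint sets of $r$ columns each. Then, for a constant $C_K$ depending only on $K$,
\[
\sum_St^{|S|}\langle\sigma_S\rangle_\beta^2\le C_K,\qquad
\sum_{S\text{ meets }A_1\text{ and }A_2}t^{|S|}\langle\sigma_S\rangle_\beta^2\le C_K\,\frac{r^2}{\ell^2}.
\]
\end{lemma}

\begin{proof}
By monotonicity we may take $\beta=\beta_0$. Put $\kappa(S)=\sum_\alpha Y^\alpha[S]^2/\sum_\alpha Y^\alpha[\varnothing]^2$. By~\eqref{exp} we have $\langle\sigma_S\rangle^2\le4\kappa(S)$. Conditioning on the spins outside two disjoint boxes and using (I1), we get $\kappa(\{x,y\})\le C|x-y|^{-1/2}$.

Let $H_0$ be the graph $H$ with $t=0$. The proof of Proposition~\ref{ident} allows a separate parameter $t_x$ on each rung. Extracting the coefficient of $\prod_{x\in S}t_x$ gives
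\[
\kappa(S)=\sum_UZ(H_0\smallsetminus U)/Z(H_0).
\]
Here $U$ contains one vertex for each $x\in S$: either the middle of its link (labels $1,1$) or one fixed end (labels $0,0$).

Superpose perfect matchings of $H_0\smallsetminus U$ and of $H_0$. The alternating path from a fixed $u\in U$ ends at another vertex $u'\in U$. Exchanging the two matchings along this path is injective and preserves the weight, so
\[
Z(H_0\smallsetminus U)\,Z(H_0)\le\sum_{u'}Z(H_0\smallsetminus\{u,u'\})\,Z\big(H_0\smallsetminus(U\smallsetminus\{u,u'\})\big).
\]
By induction, $t^{|S|}\kappa(S)$ is at most the sum over the pairings of $S$ of $\prod g_{xy}$, where $g_{xy}=Ct^2|x-y|^{-1/2}$.

Now $\sum_yg_{xy}\le C_K\ell^{-2}$, and $\sum_{y\in A_2}g_{xy}\le C_Kr\ell^{-3}$. The first sum in the lemma is at most $4\exp(\sum_{x\ne y}g_{xy})\le C_K$. The second is at most
\[
C_K\sum_{x\in A_1,\,y\in A_2}\Big(g_{xy}+\sum_{x'}g_{xx'}\sum_{y'}g_{yy'}\Big)\le C_Kr^2\ell^{-2}.\qedhere
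\]
\end{proof}

\section{The cost of a domain wall}\label{lock}
In this section $\beta=\beta_0$. We show that the types with $\alpha_2=-$ are negligible when $t\ell^{7/4}$ is large.

\subsection{Crossing estimates}
We use the following properties of the critical FK-Ising model. They hold uniformly in the boundary conditions, and also for the dual model.
\begin{enumerate}
\item[(F1)] A rectangle of bounded aspect ratio is crossed by an open path with probability at least $c$, see~\cite{DHN}.
\item[(F2)] In $B(0,2r)$ the origin is connected to $\partial B(0,r)$ with probability between $cr^{-1/8}$ and $Cr^{-1/8}$, see~\cite{DHN}.
\item[(F3)] For each $L$ there is $c>0$ with the following property. In any simply connected subgraph of $\Z^2$, two boundary arcs with effective resistance at least $1/L$ between them are connected with probability at most $1-c$, see~\cite[Theorem~1.1]{CDH}.
\end{enumerate}

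In a rectangle of bounded aspect ratio, let $\gamma_1$ be the lowest open crossing from left to right. Let $\gamma_{j+1}$ be the lowest one that is above $\gamma_j$ and has no vertex in common with it. Every open crossing meets some $\gamma_j$. The path $\gamma_j$ is found by looking only at edges on it or below it. In the part of the rectangle strictly above $\gamma_j$, the resistance between the left and right sides is at least that of the whole rectangle. Applying (F3) to this part, we get
\begin{equation}\label{geom}
\mathbb P[\gamma_j\text{ exists}]\le(1-c)^j.
\end{equation}

Below, $\omega_1$ and $\omega_2$ are independent critical FK configurations in the two layers, and the rungs are open independently with probability $t$. For a box $Q$ of radius $w$, let $kQ$ be the concentric box of radius $kw$.

\begin{lemma}\label{box}
Let $tw^{7/4}\ge1$, and let $\omega_1,\omega_2$ have free boundary conditions on $3Q$. With probability at least $c_0>0$ there is $x\in Q$ whose rung is open and which is connected, in each layer, to an open circuit around $2Q$ in $3Q\smallsetminus2Q$.
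\end{lemma}

\begin{proof}
Let $X$ be the number of such $x$. By (F1), (F2) and FKG, $\mathbb EX\ge ctw^{7/4}$. By (F2) in two disjoint boxes, distinct points $x,y$ are both connected to a circuit in a given layer with probability at most $C|x-y|^{-1/4}$. Hence $\mathbb EX^2\le\mathbb EX+Ct^2w^{7/2}$, and the Cauchy--Schwarz inequality gives the claim.
\end{proof}

\subsection{Gluing in one annulus}
Put $A(p,r)=B(p,2r)\smallsetminus B(p,r)$ and $A^+(p,r)=B(p,3r)\smallsetminus B(p,r/2)$.

\begin{lemma}\label{ann}
For every $\theta>0$ there are $\kappa,K_0>0$ with the following property. If $tr^{7/4}\ge K_0$, then one can declare some configurations $\omega_1$ on $A^+=A^+(p,r)$ to be \emph{good}, so that:
\begin{enumerate}
\item[(a)] for any boundary conditions, $\omega_1$ is good with probability at least $1-\theta$;
\item[(b)] if $\omega_1$ is good and $\omega_2$ has free boundary conditions on $A^+$, then with conditional probability at least $\kappa$ all open paths of $\omega_1$ that cross $A(p,r)$ are connected to each other inside $A^+$, using both layers and the rungs.
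\end{enumerate}
\end{lemma}

\begin{proof}
Take $p=0$. Fix a large integer $N$, put $w=r/(10N)$, and choose $K_0$ so that $tw^{7/4}\ge1$. Let $\Omega$ be the region $r\le|x|\le5r/2$. Call an open path of $\omega_1$ \emph{hooked} if it is connected inside $A^+$ to an open circuit of $\omega_2$ in $\Omega$ of diameter at least $w$.

A crossing of $A(0,r)$ contains a crossing, in the short direction, of $[r,2r]\times[-2r,2r]$ or of one of its three rotations. Consider this rectangle, and condition on $\gamma_j=\gamma$ and on the edges below $\gamma$. For $1\le i\le N$, take a box of radius $w$ centred on the vertical line with abscissa $r+(10i-5)w$. Slide it down from above the rectangle until it first meets $\gamma$, and call it $Q_i$. All vertices of $Q_i$ are on or above $\gamma$. The boxes $3Q_i$ are disjoint, and they lie in $\Omega$ and in the vertical strip of the rectangle.

Let $U_i$ be the set of edges of $3Q_i$ above $\gamma$. They are unexplored, and $\gamma$ is open. So, given all other edges, $\omega_1$ on $U_i$ dominates the restriction to $U_i$ of the free measure on $3Q_i$. Likewise $\omega_2$ on $3Q_i$ dominates the free measure.

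Suppose that the event of Lemma~\ref{box} occurs for these free samples. The circuit in the first layer meets $\gamma$, because $\gamma$ touches $Q_i$ and leaves $3Q_i$. Thus $x$ is joined to $\gamma$ in the first layer, and up to its first visit to $\gamma$ the joining path uses only $U_i$. It follows that $\gamma$ is hooked.

Each of the $N$ boxes succeeds with conditional probability at least $c_0$. Summing over $j$ with~\eqref{geom}, and over the four rectangles, we see that all crossings of $A(0,r)$ are hooked with probability at least $1-C(1-c_0)^N$. Call $\omega_1$ good if this event has conditional probability at least $1/2$ given $\omega_1$. For large $N$, Markov's inequality gives (a).

By (F1) and FKG, with probability at least $c(N)>0$ one cluster of $\omega_2$ in $A^+$ meets every path in $\Omega$ of diameter at least $w$. On this event all hooked paths are connected to each other. Both events are increasing in $\omega_2$ and the rungs, so FKG gives (b) with $\kappa=c(N)/2$.
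\end{proof}

\subsection{A winding cycle}
\begin{prop}\label{wall}
For every $\eps>0$ there is $K$ such that if $t\ell^{7/4}\ge K$, then at $\beta=\beta_0$
\[
Z^{+-}_{\ell,2\ell}\le\eps Z^{++}_{\ell,2\ell}\qquad\text{and}\qquad Z^{--}_{\ell,2\ell}\le\eps Z^{++}_{\ell,2\ell}.
\]
\end{prop}

\begin{proof}
In the FK representation of the two coupled layers, $Z^\alpha/Z^{++}$ is the probability that no open closed path changes the sign of a configuration of type $\alpha$. This FK measure dominates the independent triple formed by $\omega_1$, $\omega_2$ and the rungs, since a rung has conditional probability at least $t$ of being open. So it suffices to find in that triple, with probability at least $1-\eps$, an open closed path of homology class $(0,1)$.

\smallskip
\noindent{\it 1. A cycle with few closed edges.} Suppose that a rectangle has at most $j$ vertex-disjoint dual crossings in one direction. By Menger's theorem, $j$ dual vertices meet all of these dual crossings. Opening the edges around them shows that the rectangle has a primal crossing in the other direction with at most $4j$ closed edges.

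In a vertical strip of width $\ell/2$, apply this and the dual form of~\eqref{geom} to four crossings: vertical ones at the heights $[0,3\ell/2]$ and $[\ell,5\ell/2]$, and horizontal ones in the two overlaps. We obtain $k_0=k_0(\eps)$ such that, with probability at least $1-\eps/3$, the first layer contains a closed path $\Gamma$ of class $(0,1)$ with at most $k_0$ closed edges. Choose $\Gamma$ as a function of $\omega_1$.

\smallskip
\noindent{\it 2. Most scales are good at every point.} This is the usual argument of independence across annuli, as in~\cite{GM}. Put $b=1/(4k_0+4)$, and choose $\theta$ with $128\,\theta^b\le1/2$. Take $\kappa,K_0$ from Lemma~\ref{ann}. Let $h$ be a large integer and $r_k=8^{-k}\ell$ for $2\le k\le h$. Choose $K$, depending on $h$, so that $tr_h^{7/4}\ge K_0$.

For a fixed point $p$ the annuli $A^+(p,r_k)$ are disjoint. By (a), the probability that at least $bh$ of them are not good is at most $2^h\theta^{bh}$. A grid of mesh $r_h$ has at most $C\,64^h$ points. So, except with probability $C2^{-h}$, fewer than $bh$ of the annuli are not good at each point of the grid. From now on fix $\omega_1$ with this property and with a path $\Gamma$ as in Step~1.

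\smallskip
\noindent{\it 3. Repairing the cycle.} If $\Gamma$ is open, we are done. Otherwise its closed edges cut it into at most $k_0$ open arcs. For large $h$ we can find $2\le k_1<k_2\le h$ with $k_2-k_1\ge2bh$ such that no arc has diameter in $(r_{k_2},r_{k_1}]$. Call an arc \emph{long} if its diameter exceeds $r_{k_1}$. There is a long arc, since $\Gamma$ winds around the torus.

The piece of $\Gamma$ between two consecutive long arcs lies in $B(p,(2k_0+1)r_{k_2})$ for some grid point $p$. Both arcs cross $A(p,r_k)$ for all $k_1<k\le k_2-k_3$, where $k_3$ depends only on $k_0$. At least $bh-k_3$ of these annuli are good. On them, $\omega_2$ dominates independent free configurations.

By (b), except with probability $(1-\kappa)^{bh-k_3}$, the two arcs are joined in one of these annuli. The piece between them can then be replaced by an open path in the contractible box $B(p,3r_k)$, which does not change the homology class. There are at most $k_0$ pieces to replace, so it remains to take $h$ large.
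\end{proof}

\section{Changing the temperature}\label{temp}
In this section we show that $\Theta(\ell,2\ell)$ is Lipschitz in $\beta$ on the scale $1/\ell$. A direct comparison of the measures would lose a factor $\sqrt{\log\ell}$, because the specific heat diverges. We avoid this loss by separating the energy from the rungs one scale at a time.

\subsection{The transfer matrix of one layer}
Let $n$ be even and $\beta_0/2\le\beta<\beta_0$. We recall the diagonalization from~\cite{SML}. On each eigenspace of the spin flip, a change of basis independent of $\beta$ identifies $V^\pm$ with the restriction to an invariant subspace of
\[
(2\sinh2\beta)^{n/2}\bigotimes_{q\in Q}V_q.
\]
Here $Q$ is the set of odd multiples, or the set of even multiples, of $\pi/n$ in $[0,\pi]$. The matrices $V_q$ are positive definite, and $V_q$, $V_q^{-1}$ and $\partial_\beta V_q$ are uniformly bounded. The eigenvalues of $V_q$ are $e^{\epsilon_q},1,1,e^{-\epsilon_q}$ for $0<q<\pi$, and $e^{\pm\epsilon_q/2}$ for $q\in\{0,\pi\}$, where
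\[
\cosh\epsilon_q=\cosh2\beta\coth2\beta-\cos q,\qquad\epsilon_q>0.
\]
In particular $\epsilon_q\ge cq$.

Let $\Lambda_Q$ be the top eigenvalue of the displayed product. The top eigenvalue $\lambda$ of $V^+$ is $\Lambda_Q$ for the odd multiples, and $\Lambda_Q\le\lambda$ in both cases. For either sign put
\[
\hat V=V^\pm/\lambda,\qquad D=\hat V^{-1/2}(\partial_\beta\hat V)\hat V^{-1/2}.
\]
Thus $\|\hat V\|\le1$, and for $m\ge n/4$
\begin{equation}\label{trV}
\tr\hat V^m\le2\max_Q\prod_{q\in Q}(1+e^{-m\epsilon_q})^2\le C.
\end{equation}

\begin{lemma}\label{ferm}
One has $\|D\|\le Cn$, and $\|\hat V^dD\hat V^d\|\le C(n/d)^{3/4}$ for $1\le d\le n$.
\end{lemma}

\begin{proof}
Let $\hat V_q$ be $V_q$ divided by its top eigenvalue, and put $D_q=\hat V_q^{-1/2}(\partial_\beta\hat V_q)\hat V_q^{-1/2}$. Then
\[
D=\sum_qD_q+\partial_\beta\log(\Lambda_Q/\lambda).
\]
The function $q\mapsto\partial_\beta\epsilon_q$ is a multiple of $1/\sinh\epsilon_q$, so it is monotone. It is uniformly bounded, as one sees at $q=0$. The last term above is the difference of its sums over two interlacing sets, and hence is bounded. Since $\|D_q\|\le C$, the first claim follows.

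Let $\Pi_q$ be the projection onto the orthogonal complement of the top eigenvector of $V_q$. The top eigenvalue of $\hat V_q$ is constant in $\beta$, so $(1-\Pi_q)D_q(1-\Pi_q)=0$. Thus
\[
D_q=\Pi_qD_q+(1-\Pi_q)D_q\Pi_q.
\]
Put $U=\bigotimes_q\hat V_q$ and $\mathcal N=\sum_q\Pi_q$. Every term of $U^d(\sum_qD_q)U^d$ has a factor $\Pi_q$ next to $U^d$. So it suffices to bound $\sum_q\|\Pi_qU^d\varphi\|$ for unit vectors $\varphi$. We have
\[
\sum_q\|\Pi_qU^d\varphi\|\le\sum_qe^{-d\epsilon_q/2}\|\Pi_qU^{d/2}\varphi\|\le\Big(\sum_qe^{-d\epsilon_q}\Big)^{1/2}\|\mathcal NU^d\|^{1/2}.
\]
The sum in parentheses is at most $Cn/d$. On the subspace $\mathcal N=k$ one has $U\le e^{-ck(k-1)/n}$. Therefore $\|\mathcal NU^d\|\le C(n/d)^{1/2}$, and the second claim follows.
\end{proof}

\subsection{The Lipschitz bound}
\begin{prop}\label{lip}
Let $\ell\ge8$ and $t\ell^{7/4}\le2K$. Then $|\partial_\beta\Theta(\ell,2\ell)|\le C_K\ell$ for $\beta_0/2\le\beta<\beta_0$.
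\end{prop}

\begin{proof}
Let $n=2\ell$ and $m\in\{\ell,2\ell\}$, and put $\hat Z^\alpha=\lambda^{-2m}Z^\alpha_{m,n}$. The powers of $\lambda$ cancel in $\Theta$, and $\hat Z^{++}\ge1$ by~\eqref{exp}. So it suffices to prove that $|\partial_\beta\hat Z^\alpha|\le C_K\ell$ for each $\alpha$.

Put $W=\hat V\otimes\hat V$, $T=W^{1/2}GW^{1/2}$ and $\mathcal D=D\otimes1+1\otimes D$. Let $P$ be the identity or the flip $F$, according to $\alpha_1$. It commutes with these three matrices, and
\[
\hat Z^\alpha=\tr PT^m,\qquad\partial_\beta\hat Z^\alpha=m\tr P\mathcal DT^m.
\]
We have to show that the last trace is bounded by $C_K$.

Let $X_d=W^dT^{m-2d}W^d$, so that $X_0=T^m$. Let $d$ run through $0,1,2,4,\dots,d_*$, where $m/8<d_*\le m/4$. For consecutive values $d<d'$ put $r=d'-d$. Then
\[
X_d-X_{d'}=W^d(AA^*-BB^*)W^d,\qquad A=T^rT^{m/2-d'},\quad B=W^rT^{m/2-d'}.
\]
The squared Hilbert--Schmidt norms of $A$, $B$ and $A-B$ are
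\[
\tr T^{m-2d},\qquad\tr W^{2r}T^{m-2d'},\qquad\tr(T^r-W^r)^2T^{m-2d'}.
\]
Each of them is $\lambda^{-2(m-2d)}$ times a part of the sum~\eqref{exp} on the torus of length $m-2d$. In the third, only sets $S$ that meet both of two blocks of $r$ columns contribute. By~\eqref{exp}, \eqref{trV} and Lemma~\ref{pair}, the first two are at most $C_K$ and the third is at most $C_Kr^2/\ell^2$. Hence the trace norm of $AA^*-BB^*$ is at most $C_Kr/\ell$.

Lemma~\ref{ferm} now bounds $|\tr P\mathcal D(X_d-X_{d'})|$ by $C_K$ for $d=0$, and by
\[
C_K(\ell/d)^{3/4}(d/\ell)=C_K(d/\ell)^{1/4}
\]
for $d\ge1$. These bounds have a bounded sum over dyadic $d$. Finally,
\[
|\tr P\mathcal DX_{d_*}|\le\|W^{d_*}\mathcal DW^{d_*}\|\,\tr T^{m-2d_*}\le C_K.\qedhere
\]
\end{proof}

\section{Long-range order}\label{end}
In this section we pass from one torus to the infinite system.

\subsection{Doubling}
The following lemma is the doubling argument of~\cite{OAI}, adapted to $\ZZ$. Let $\lambda_0\ge\lambda_1\ge\dots$ be the eigenvalues of the matrix $\T$ in~\eqref{trace} for the height $n$, and put $\xi(m,n)=\sum_{j\ge1}(\lambda_j/\lambda_0)^m$.

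\begin{lemma}\label{dbl}
If $\Theta(\ell,2\ell)\le1/200$, then $\xi(2^k\ell,2^{k+1}\ell)\le e^{-2^k}$ for all $k\ge0$.
\end{lemma}

\begin{proof}
By~\eqref{trace}, $e^{\Theta(m,n)}=(1+\xi(m,n))^2/(1+\xi(2m,n))$. Also $\xi(2m,n)$ is at most both $\xi(m,n)$ and $\xi(m,n)^2$. Hence $\Theta\ge0$, and if $\Theta(m,n)\le1$ then
\[
\xi(m,n)\le2\Theta(m,n),\qquad\Theta(2m,n)\le2\xi(m,n)^2\le8\Theta(m,n)^2.
\]
The symmetry $\ZZ_{m,n}=\ZZ_{n,m}$ gives
\[
\Theta(m,4m)=2\Theta(m,2m)+\Theta(2m,2m)-2\Theta(2m,m).
\]
So if $\Theta(m,2m)\le1/8$, then $\Theta(m,4m)\le3\Theta(m,2m)$, and therefore $\Theta(2m,4m)\le72\,\Theta(m,2m)^2$. Since $72/200<1/e$, induction gives $72\,\Theta(2^k\ell,2^{k+1}\ell)\le e^{-2^k}$.
\end{proof}

Fix $K\ge1$ as in Proposition~\ref{wall} with $\eps=10^{-4}$. From now on constants may depend on $K$. For small $R$ and $\beta\in[\beta_0/2,\beta_0]$, put $t=\tanh(\beta R)$, and let $\ell$ be the least integer with $t\ell^{7/4}\ge K$. Then $t\ell^{7/4}\le2K$, and $\ell$ is of order $R^{-4/7}$.

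For two layers put $\mathfrak m=\langle\sigma_0\rangle^+$, and let $g(x)$ be the two-point function of the plus state at distance $x$ along a coordinate line of one layer.

\begin{prop}\label{gap}
There is $c_1>0$ such that for $\beta_0-c_1/\ell\le\beta\le\beta_0$ and all integers $x,y\ge0$
\[
0\le g(x+y)-\mathfrak m^2\le e^{-y/(2\ell)}g(x).
\]
\end{prop}

\begin{proof}
Keep $t$ fixed. At $\beta_0$, Propositions~\ref{cover} and~\ref{wall} give $\ZZ_{2\ell,2\ell}\ge(1-4\eps)^2\ZZ_{\ell,2\ell}^2$. Hence $\Theta(\ell,2\ell)\le1/400$ at $\beta_0$. By Proposition~\ref{lip}, $\Theta(\ell,2\ell)\le1/200$ at $\beta$ if $c_1$ is small. So Lemma~\ref{dbl} applies.

Let $k\ge2$, $m=2^k\ell$, $n=2m$ and $\delta=e^{-2^k}$. Since $Z^{+-}\le Z^{++}$ for every length, $\lambda_0$ is the Perron eigenvalue of $\T^+$. Let $\nu_0\ge\nu_1\ge\dots$ be the eigenvalues of $\T^+/\lambda_0$ on the subspace $F=-1$. From $Z^{-+}_{m,n}\ge0$ we get $\sum_j\nu_j^m\le1+\delta$. On the square torus,
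\[
Z^{-+}_{n,n}=Z^{+-}_{n,n}\le2\tr(\T^-|_{F=1})^{2m}\le2\delta^2\lambda_0^{2m},
\]
so $\sum_j\nu_j^{2m}\ge1-2\delta^2$. Dividing the two estimates gives $\nu_0^m\ge1-2\delta$. Consequently $\nu_1^m\le3\delta$, and so $\nu_1\le e^{-1/(2\ell)}$.

A spin changes sign under $F$. Hence on the infinite cylinder of circumference $n$ the two-point function along the axis is $g_k(x)=\sum_ja_j\nu_j^x$, with $a_j\ge0$ and $\sum_ja_j=1$. Therefore
\[
0\le g_k(x+y)-a_0\nu_0^{x+y}\le e^{-y/(2\ell)}g_k(x).
\]

Let $k\to\infty$ along a subsequence on which $a_0$ and the cylinder measures converge. Note that $\nu_0\to1$. The limit measure is a Gibbs state invariant under translations and under the exchange of the layers. By Raoufi's theorem~\cite{Rao}, such a state is a mixture of the plus and minus states, so $g_k\to g$. We obtain the claimed inequality with $\lim a_0$ in place of $\mathfrak m^2$. Since $g(x)\to\mathfrak m^2$ as $x\to\infty$, the two numbers are equal.
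\end{proof}

\subsection{Mean-field bounds}
The next lemma is classical, compare~\cite{Tho,Pea}. We include the short proof.

\begin{lemma}\label{mf}
Let $h\ge0$ and $a>0$ satisfy $M(\beta,2\beta Ra+h)<a$. Then, on $\Z^2\times I$ with the field $h$, the plus state has magnetization at most $a$ at every vertex.
\end{lemma}

\begin{proof}
By increasing $h$ slightly we may assume $h>0$. The plus state is then the limit of finite volumes with free boundary conditions, and we work in such a volume. For $s\in[0,1]$ give each rung the coupling $s\beta R$, and add the field $(1-s)\beta Ra$ at both of its ends. At $s=0$ the layers are independent, and all magnetizations are less than $a$. Write $\langle\cdot\,;\cdot\rangle$ for the covariance. By GHS,
\[
\frac{d}{ds}\langle\sigma_x\rangle\le\beta R\sum_{yy'\text{ a rung}}\Big((\langle\sigma_{y'}\rangle-a)\langle\sigma_x;\sigma_y\rangle+(\langle\sigma_y\rangle-a)\langle\sigma_x;\sigma_{y'}\rangle\Big).
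\]
The right side is nonpositive as long as all magnetizations are at most $a$. So they stay below $a$ up to $s=1$.
\end{proof}

\subsection{Proof of Theorems~\ref{main} and~\ref{two}}\leavevmode

\smallskip
\noindent{\it 1. Upper bounds.} For $\beta<\beta_0$, GHS gives $M(\beta,h)\le\chi(\beta)h$. If $2\beta R\chi(\beta)<1$, then Lemma~\ref{mf} applies with $h=0$ and every $a>0$, so there is no spontaneous magnetization. By (I2), $\beta_0-\beta_c(I,R)\le CR^{4/7}$.

Next let $\beta_0/2\le\beta\le\beta_0$, $h=\ell^{-15/8}$ and $a=C_1\ell^{-1/8}$. By (I3),
\[
M(\beta,2\beta Ra+h)\le C(1+C_1)^{1/15}\ell^{-1/8}<a
\]
for large $C_1$. So the magnetization in the field $h$ is at most $a$. In particular, in zero field $\langle\sigma_x\rangle^+\le CR^{1/14}$.

\smallskip
\noindent{\it 2. Correlations of two layers.} We use the argument of Buckingham and Gunton~\cite{BG}. Let $\Sigma$ be the sum of the spins in an $\ell\times\ell$ square of one layer, and let $h,a$ be as in Step~1. In the plus state tilted by $e^{h'\Sigma}$, with $0\le h'\le h$, the mean of $\Sigma$ is at most $\ell^2a$. All moments of $\Sigma$ in the plus state are nonnegative. Hence
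\[
\tfrac12h^2\langle\Sigma^2\rangle^+\le\langle e^{h\Sigma}\rangle^+\le e^{h\ell^2a}=e^{C_1}.
\]
By the inequalities of Messager and Miracle-Sol\'e~\cite{MMS}, any two spins of the square have correlation at least $g(2\ell)$. Thus $g(2\ell)\le C\ell^{-1/4}$. For $\beta_0-c_1/\ell\le\beta\le\beta_0$ and $x\ge2\ell$, Proposition~\ref{gap} now gives
\begin{equation}\label{dec}
0\le g(x)-\mathfrak m^2\le C\ell^{-1/4}e^{-x/(2\ell)}.
\end{equation}
This proves Theorem~\ref{two}.

\smallskip
\noindent{\it 3. Lower bounds.} Deleting the rungs decreases $g$. So (I2) gives $g(j\ell)\ge c(j\ell)^{-1/4}$ whenever $j\ell(\beta_0-\beta)\le1$. Choose an absolute constant $j\ge2$ so large that the right side of~\eqref{dec} at $x=j\ell$ is at most half of this lower bound. Then
\[
\mathfrak m^2\ge\tfrac12c\,(j\ell)^{-1/4}\qquad\text{for}\quad0\le\beta_0-\beta\le\min(c_1,1/j)/\ell.
\]
Since $\ell$ is of order $R^{-4/7}$, this says that $\mathfrak m\ge cR^{1/14}$ for $\beta_0-cR^{4/7}\le\beta\le\beta_0$.

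Every vertex of $\Z^2\times I$ belongs to a pair of adjacent layers, and adding the other layers increases the magnetization. The same lower bound therefore holds for every $I$. In particular $\beta_c(I,R)\le\beta_0-cR^{4/7}$, which completes the proof of Theorem~\ref{main}.\qed

\begin{proof}[Proof of Corollary~\ref{nnn}]
The graph of this model is $\V_\circ\cup\V_\bullet$ from Section~\ref{dim}, with a rung in every unit square. It contains the two-layer graph, which gives the lower bounds. Each vertex has four rungs, so Lemma~\ref{mf} holds with $4$ in place of $2$. Step~1 then gives the upper bounds.
\end{proof}

\end{document}
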